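\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
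\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Test elements in excellent rings containing a field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reduced quasi-excellent ring containing a field has a completely stable test element. The ring may have infinite Krull dimension, and no finiteness over a base ring is assumed. In characteristic $p$ this answers a question of Hochster and Huneke, and we show further that the big test ideal commutes with every regular base change. In characteristic $0$ we show that the test ideal contains the multiplier ideal. In both cases we deduce that the Jacobian ideal of any reduced quotient of an excellent regular ring lies in the test ideal.
\end{abstract}
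\maketitle

\section{Introduction}
Test elements appeared together with tight closure in the work of Hochster and Huneke \cite{HH90}. They allow a single multiplier to be used in all tight closure tests over a ring, and many theorems of the subject assume that they exist. The question whether every reduced excellent ring has one goes back to the beginning of the theory.

In characteristic $p$ the answer is known to be positive for $F$-finite rings \cite{HH89}, for rings essentially of finite type over an excellent local ring \cite{HH94}, for excellent rings of dimension at most $2$ \cite{Abe93}, and for excellent $F$-pure rings \cite{Sha10}. It is also known for quotients of excellent regular rings whose Frobenius map is intersection flat \cite{Sha12}; see also \cite{Eps21,DEST}. In characteristic $0$, Hochster and Huneke treated affine algebras \cite{HH99}. Jiang \cite{Jia21} showed, in both characteristics, that the Jacobian ideal lies in the test ideal for localizations of absolutely reduced equiheight algebras of finite type over a power series ring. In characteristic $0$ he deduced that test elements exist in reduced equiheight algebras essentially of finite type over an excellent local ring.

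In this paper we remove the local base ring and the equiheight condition, and settle the existence question for all excellent rings containing a field.

\begin{defn}
If $R$ has characteristic $p>0$, its \emph{big test ideal} is $\tau_b(R)=\bigcap_M\Ann_R 0^*_M$, where $M$ runs over all $R$-modules. If $R$ contains a field $K$ of characteristic $0$, its \emph{test ideal for $K$-tight closure} is $\tau_K(R)=\bigcap_M\Ann_R 0^{*K}_M$, where $M$ runs over the finitely generated $R$-modules.
\end{defn}

\begin{conv}
Given rings are noetherian. A ring map is \emph{regular} if it is flat with geometrically regular fibers. We write $\tau(R)$ for $\tau_b(R)$ in characteristic $p$ and for $\tau_K(R)$ in characteristic $0$, where $K$ may be any subfield of $R$. Let $R^\circ$ be the complement of the union of the minimal primes. A \emph{test element} is an element of $\tau(R)\cap R^\circ$. It is \emph{completely stable} if it is a test element in $\widehat{R_\fp}$ for every prime $\fp$. Note that $\tau_b(R)$ is contained in the finitistic test ideal used in \cite{Jia21}.
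\end{conv}

Our main result is the following.

\begin{thm}\label{thm-A}
Let $R$ be a quasi-excellent ring containing a field, and let $\fa$ be an ideal such that $R$ is regular outside $V(\fa)$. There is an integer $N$ such that
\[
\fa^NR'\subseteq\tau(R')\qquad\text{for every regular map }R\to R'.
\]
In particular, every $c\in R^\circ$ such that $R_c$ is regular has a power that is a completely stable test element. Such elements exist whenever $R$ is reduced.
\end{thm}

Each characteristic has a sharper statement. The first is due to Lyubeznik and Smith \cite{LS01} for localizations and completions of $F$-finite rings.

\begin{thm}\label{thm-B}
Let $R$ be a reduced quasi-excellent ring of characteristic $p$. Then $\tau_b(R)R'=\tau_b(R')$ for every regular map $R\to R'$. In particular, the big test ideal commutes with localization and completion, and $c\in R$ has a power in $\tau_b(R)$ if and only if $R_c$ is strongly $F$-regular, that is, $\tau_b(R_c)=R_c$.
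\end{thm}

In the second, $\tr(W)=\sum_{\varphi\in\Hom_R(W,R)}\varphi(W)$ is the trace ideal of a module $W$. The other terms are recalled in Section~\ref{sn-pre}.

\begin{thm}\label{thm-C}
Let $R$ be a reduced quasi-excellent $\QQ$-algebra with a pseudo-dualizing complex, and let $Y\to\Spec R$ be a regular alteration. Then $\tr(\Gamma(Y,\omega_Y))R'\subseteq\tau_K(R')$ for every regular map $R\to R'$ and every subfield $K\subseteq R'$. In particular, if $R$ is a normal domain with a dualizing complex, then $\tau_K(R')$ contains the expansion of the de Fernex--Hacon multiplier ideal of $R$.
\end{thm}

These results give a Jacobian theorem for arbitrary derivations.

\begin{thm}\label{thm-D}
Let $T$ be an excellent regular ring containing a field, let $I$ be a radical ideal whose minimal primes have height at most $h$, and let $R=T/I$. For any $f_1,\dots,f_h\in I$ and any derivations $\delta_1,\dots,\delta_h$ of $T$, the image of $\det(\delta_i(f_j))$ lies in $\tau(R')$ for every regular map $R\to R'$.
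\end{thm}

\begin{rmk}
Theorem~\ref{thm-A} contains \cite[Theorem 1.9]{Jia21}. Theorem~\ref{thm-D} contains \cite[Theorems 1.5 and 1.7]{Jia21}: take $T=K[[x_1,\dots,x_n]][z_1,\dots,z_m]$, an ideal $I$ of pure height $h$, and partial derivatives for the $\delta_i$. We make no claim that the finitistic test ideal commutes with localization.
\end{rmk}

Section~\ref{sn-pre} collects the results that we quote. The main step is in Section~\ref{sn-order}, where we show that the kernel of $u\mapsto xu^q$ on injective modules is cut out by a single ideal of $R$. Hochster and Yao \cite{HY}, and in greater generality Lyu and Meng \cite[Appendix A]{LM}, studied the locus where this kernel vanishes, and proved that the $F$-pure and strongly $F$-regular loci are open. Like them, we use duality generically along $V(\fp)$. The new point is to control the kernel on the whole $\fp^n$-torsion, and then to remove $\fp^n$ by the Artin--Rees lemma and Nakayama's lemma. Section~\ref{sn-p} deduces the results in characteristic $p$.

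Section~\ref{sn-0} treats characteristic $0$. For affine algebras, Theorem~\ref{thm-C} is essentially known from work of Epstein, McDonald, R.G.\ and Schwede \cite{EMRS}, which rests on \cite{MS97,Smi00,Har01}. We reduce to that case by approximating a power series ring by smooth algebras, as in \cite{HH99,Jia21}, and we descend an alteration along with the ring. Section~\ref{sn-jac} proves Theorem~\ref{thm-D}.

\section{Preliminaries}\label{sn-pre}
\subsection{Regular maps}
A ring $R$ is \emph{quasi-excellent} if $R\to\widehat{R_\fp}$ is regular for all primes $\fp$ and every finitely generated $R$-algebra has open regular locus.

\begin{thm}\label{thm-reg}
Let $R\to R'$ be a regular map.
\begin{enumerate}
\item \textup{(Radu, Andr\'e \cite{Rad92,And93})} In characteristic $p$, the relative Frobenius map $F^e_*R\otimes_RR'\to F^e_*R'$ is faithfully flat for every $e$.
\item \textup{(Andr\'e \cite{And74})} If $R$ is quasi-excellent, then $R\to\widehat{R'_\fn}$ is regular for every prime $\fn$ of $R'$.
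\item \textup{(Popescu; see \cite{Swa98})} $R'$ is a filtered colimit of smooth $R$-algebras.
\end{enumerate}
\end{thm}

Part (2) is a case of Andr\'e's theorem that a flat local map from a quasi-excellent local ring is regular if its closed fiber is geometrically regular.

\subsection{Pseudo-dualizing complexes}
A complex $D\in D^b_{\mathrm{coh}}(R)$ is \emph{pseudo-dualizing} if $D_\fp$ is a dualizing complex of $R_\fp$ for every prime $\fp$. When $\dim R<\infty$ this is the same as a dualizing complex. We use the standard facts on dualizing complexes and local duality from \cite{Har66}.

\begin{thm}[{Lyu \cite[Theorem 6.5, Lemma 4.4, Corollary 4.5]{Lyu}}]\label{thm-lyu}
\leavevmode
\begin{enumerate}
\item Every quasi-excellent ring has a faithfully flat \'etale extension that has a pseudo-dualizing complex.
\item If $D$ is pseudo-dualizing for $R$ and $\pi:Y\to\Spec R$ is separated and of finite type, then $\pi^!D$ is pseudo-dualizing for $Y$. In particular, $\RHom_R(R/J,D)$ is bounded for every ideal $J$.
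\end{enumerate}
\end{thm}

\subsection{Alterations}\label{ssn-alt}
Let $R$ be reduced, with a pseudo-dualizing complex $D$. A \emph{regular alteration} is a projective surjective morphism $\pi:Y\to\Spec R$ such that $Y$ is regular and each component of $Y$ maps generically finitely onto a component of $\Spec R$. On each component of $Y$, the complex $\pi^!D$ is a shift of an invertible sheaf $\omega_Y$. We put
\[
W_Y=\Gamma(Y,\omega_Y).
\]
If $R$ is local, this finitely generated module is independent of $D$ up to isomorphism. If $R\to A$ is regular and $A$ is local, then $D\otimes_RA$ is dualizing, $Y_A=Y\times_RA$ is a regular alteration of $\Spec A$, and flat base change gives
\begin{equation}\label{eq-W}
W_{Y_A}\cong W_Y\otimes_RA,\qquad \tr(W_{Y_A})=\tr(W_Y)A.
\end{equation}

Let $R$ be in addition a quasi-excellent $\QQ$-algebra. By Temkin \cite{Tem08} it has a \emph{resolution}, that is, a regular alteration that is an isomorphism over the regular locus. If $R$ is a normal domain with a dualizing complex, then McDonald \cite{McD} proved that the multiplier ideal of de Fernex and Hacon \cite{dFH09} equals $\sum_Y\tr(W_Y)$, where $Y$ runs over the regular alterations. (Allowing proper $Y$ gives the same sum. By Chow's lemma and resolution, such a $Y$ is birationally dominated by a projective one with the same $W_Y$.)

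\subsection{Tight closure}
In characteristic $p$ we write $q=p^e$. For an $R$-module $M$, let $F^e_R(M)$ be its base change along the $e$th Frobenius map, and let $u^q\in F^e_R(M)$ be the image of $u\in M$. Thus $xu^q=0$ if and only if $F^e_*x\otimes u=0$ in $F^e_*R\otimes_RM$. By definition, $u\in0^*_M$ if there is $d\in R^\circ$ with $du^q=0$ for all $q\gg0$.

In characteristic $0$ we follow \cite{HH99}; see \cite[Section 5]{Jia21} for a summary. Let $M$ be finitely generated and $u\in M$. If $R$ is a finitely generated $K$-algebra, one spreads out $(R,M,u)$ over a finitely generated $\ZZ$-subalgebra $\cA\subseteq K$. Then $u\in0^{*K}_M$ means that $u_\kappa\in0^*_{M_\kappa}$ for the residue fields $\kappa$ of all closed points in a dense open subset of $\Spec\cA$.

For a general $K$-algebra $R$, the element $u$ is in the \emph{direct} $K$-tight closure of $0$ if $(M,u)$ is the base change of a pair $(M_0,u_0)$ over a finitely generated $K$-algebra with $u_0\in0^{*K}_{M_0}$. Finally, $u\in0^{*K}_M$ if $u$ is in the direct $K$-tight closure of $0$ after base change to each $\widehat{R_\fp}/P$, where $\fp$ is a prime of $R$ and $P$ is a minimal prime of $\widehat{R_\fp}$. These notions persist under maps of $K$-algebras.

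\section{Order Ideals and the Frobenius Map}\label{sn-order}
In this section $R$ has characteristic $p$, and we fix $q=p^e$ and $x\in R$. The letter $L$ always denotes a finitely generated $R$-submodule of $F^e_*R$ that contains $F^e_*x$. Its \emph{order ideal} is
\[
\fo(L)=\{\varphi(F^e_*x):\varphi\in\Hom_R(L,R)\}.
\]
If $L\subseteq L'$, then $\fo(L')\subseteq\fo(L)$. Our goal is to show that this descending family stabilizes.

\begin{thm}\label{thm-order}
If $R$ is quasi-excellent, then there is a smallest ideal $\fo_e(x)$ among the ideals $\fo(L)$.
\end{thm}

The next lemma relates order ideals to tight closure.

\begin{lem}\label{lem-order}
Let $R\to R'$ be a regular map.
\begin{enumerate}
\item Let $E$ be an injective $R'$-module and $u\in E$. Then $xu^q=0$ in $F^e_{R'}(E)$ if and only if $\fo(L)u=0$ for some $L$.
\item An ideal $J\subseteq R'$ is the smallest of the ideals $\fo(L)R'$ if and only if
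\begin{equation}\label{eq-J}
xu^q=0\iff Ju=0\qquad\text{for all injective $R'$-modules $E$ and all $u\in E$.}
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
(1) The map $F^e_*R\otimes_RE\to F^e_*R'\otimes_{R'}E$ is injective by Theorem~\ref{thm-reg}(1). Hence $xu^q=0$ if and only if $F^e_*x\otimes u=0$ in $L\otimes_RE$ for some $L$. Since $R'$ is flat, $E$ is injective over $R$, so $L\otimes_RE\cong\Hom_R(\Hom_R(L,R),E)$. This isomorphism sends $F^e_*x\otimes u$ to the map $\varphi\mapsto\varphi(F^e_*x)u$.

(2) If $J$ is the smallest, then \eqref{eq-J} follows from (1). Conversely, assume \eqref{eq-J}. Apply it and (1) to the class of $1$ in the injective hull of $R'/J$. This shows that $\fo(L)R'\subseteq J$ for some $L$. The same argument with $R'/\fo(L')R'$ shows that $J\subseteq\fo(L')R'$ for every $L'$.
\end{proof}

\subsection{The local case}
The following computation is a variant of those in \cite{Fed83,LS01,Sha12}.

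\begin{prop}\label{prop-local}
If $R$ is quasi-excellent and $\fp$ is a prime, then there is a smallest ideal among the $\fo(L)R_\fp$.
\end{prop}
\begin{proof}
Let $A=\widehat{R_\fp}$. By Lemma~\ref{lem-order} and faithful flatness, it suffices to find an ideal of $A$ that satisfies \eqref{eq-J} for $R'=A$. Write $A=T/\fb$ with $T=k[[y_1,\dots,y_n]]$, and lift $x$ to $T$.

Let $E$ be an injective $A$-module and $G$ its injective hull over $T$, so that $E=(0:_G\fb)$. The functor $F^e_T$ is exact, and $G'=F^e_T(G)$ is injective \cite[Proposition 1.5]{HS93}. Therefore
\[
F^e_T(E)=(0:_{G'}\fb^{[q]}),\qquad \fb F^e_T(E)=\bigl(0:_{G'}(\fb^{[q]}:\fb)\bigr).
\]
For the second equality, apply $\Hom_T(-,G')$ to the injection $T/(\fb^{[q]}:\fb)\to(T/\fb^{[q]})^{\oplus l}$ given by $l$ generators of $\fb$. Now $F^e_A(E)=F^e_T(E)/\fb F^e_T(E)$, and the annihilator of $u^q\in G'$ is $(\Ann_Tu)^{[q]}$. Hence
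\[
xu^q=0\text{ in }F^e_A(E)\iff x(\fb^{[q]}:\fb)\subseteq(\Ann_Tu)^{[q]}.
\]

Every element of $T$ has a unique convergent expansion $\sum_\mu a_\mu^q\mu$ with $a_\mu\in T$. Here $\mu$ runs over the products of a member of a fixed $k^q$-basis of $k$ and a monomial in the $y_i$ with all exponents less than $q$. Since ideals of $T$ are closed, the element lies in $\fc^{[q]}$ if and only if every $a_\mu$ lies in $\fc$. So the coefficients $a_\mu$ of the elements of $x(\fb^{[q]}:\fb)$ generate the required ideal.
\end{proof}

\subsection{Generic behavior along a closed subset}
Fix a prime $\fp$. For a prime $\fq\supseteq\fp$ and a complex $X$ of $R$-modules, put
\[
s(\fq)=\dim(R/\fp)_\fq,\qquad \cH_\fq(X)=H^{s(\fq)}\bigl(\RG_{\fq}X_\fq\bigr),\qquad E_\fq=E_R(R/\fq).
\]
The functor $\cH_\fq$ commutes with $F^e_*$. We say that a statement holds for \emph{general} $\fq\supseteq\fp$ if it holds on $V(\fp)\cap D(g)$ for some $g\notin\fp$. In proving such a statement we may invert finitely many elements outside $\fp$.

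\begin{lem}\label{lem-flat}
Let $R$ be quasi-excellent. Let $M$ be a finitely generated module killed by a power of $\fp$, and let $N\subseteq F^e_*M$ be a finitely generated $R$-submodule. Then $\cH_\fq(N)\to\cH_\fq(F^e_*M)$ is injective for general $\fq\supseteq\fp$.
\end{lem}
\begin{proof}
We may assume that $\Lambda=R/\fp$ is regular and that $M$ has a finite filtration with factors $\Lambda$. Then $(F^e_*M)/N$ has a finite filtration with factors $\Lambda^{1/q}/N_j$, where each $N_j$ is a finitely generated $\Lambda$-submodule of $\Lambda^{1/q}$.

The domain $\Lambda_j=\Lambda[N_j]$ is finite over $\Lambda$. After inverting a nonzero element of $\Lambda$, we may assume that each $\Lambda_j$ is regular and that $\Lambda_j$ and $\Lambda_j/N_j$ are free over $\Lambda$. The extension of regular rings $\Lambda_j\subseteq\Lambda^{1/q}$ is a homeomorphism on spectra, so it is faithfully flat by \cite[Theorem 23.1]{Mat86}. Thus $\Lambda^{1/q}/\Lambda_j$ is flat over $\Lambda_j$, hence over $\Lambda$. It follows that $\Lambda^{1/q}/N_j$ is flat over $\Lambda$.

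A flat module over the regular local ring $\Lambda_\fq$ has no local cohomology in degrees below $s(\fq)$. The same is therefore true of $((F^e_*M)/N)_\fq$, and the long exact sequence gives the result.
\end{proof}

\begin{prop}\label{prop-generic}
Let $R$ be quasi-excellent with a pseudo-dualizing complex $D$. Choose $L$ such that $\fo(L)R_\fp$ is smallest, and fix $n\geqslant1$. Then for general $\fq\supseteq\fp$, every $u\in E_\fq$ with $\fp^nu=0$ and $xu^q=0$ is killed by $\fo(L)$.
\end{prop}
\begin{proof}
Shift $D$ so that $D_\fp$ is normalized. Then $\RG_\fq D_\fq\cong E_\fq[-s(\fq)]$, and so $\cH_\fq(D)=E_\fq$, for all $\fq\supseteq\fp$.

\emph{Step 1. There is a morphism $\theta:D\to F^e_*D^{\oplus r}$ in $D(R)$ such that, for all $\fq\supseteq\fp$,}
\begin{equation}\label{eq-theta}
\ker\cH_\fq(\theta)=\{u\in E_\fq:xu^q=0\}.
\end{equation}
Let $G=\mathrm{L}F^e_R(D)\in D^-_{\mathrm{coh}}(R)$, so that $F^e_*G=F^e_*R\otimes^{\mathrm L}_RD$. Let $\psi:D\to F^e_*G$ be induced by the map $R\to F^e_*R$ with $1\mapsto F^e_*x$. Since $\RG_\fq$ commutes with derived tensor products, $\cH_\fq(\psi)$ is the map
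\[
E_\fq\to F^e_*R\otimes_RE_\fq,\qquad u\mapsto F^e_*x\otimes u.
\]
Because $G\in D^-_{\mathrm{coh}}(R)$ and $D\in D^b_{\mathrm{coh}}(R)$, the module $\Hom_{D(R)}(G,D)$ is finitely generated and its formation commutes with localization. Let $\varphi_1,\dots,\varphi_r$ generate it. By local duality, $\varphi\mapsto\cH_\fq(\varphi)$ induces an isomorphism
\[
\Hom_{D(R)}(G,D)\otimes_R\widehat{R_\fq}\cong\Hom_R(\cH_\fq(G),E_\fq).
\]
(For fixed $\fq$, truncating $G$ far to the left changes neither side, so the bounded form of local duality suffices.) Since $E_\fq$ is a cogenerator over $R_\fq$, the maps $\cH_\fq(\varphi_i)$ have no common kernel. Hence $\theta=F^e_*(\varphi_1,\dots,\varphi_r)\circ\psi$ satisfies \eqref{eq-theta}.

\emph{Step 2. Restriction to the $\fp^n$-torsion.} For $m\geqslant1$ let $D_m=\RHom_R(R/\fp^m,D)$, with its natural map $\iota_m:D_m\to D$. Since $\RG_\fq$ commutes with $\RHom_R(R/\fp^m,-)$, the map $\cH_\fq(\iota_m)$ is the inclusion $(0:_{E_\fq}\fp^m)\subseteq E_\fq$.

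The morphism $\theta\iota_n$ is adjoint to a morphism $X\to D^{\oplus r}$, where $X=\mathrm{L}F^e_R(D_n)$. Represent $X$ by a bounded above complex of finite free modules, and $D^{\oplus r}$ by a bounded below complex $I^\bullet$ of injectives. The cohomology of $X$ is $\fp$-power torsion, so the morphism is represented by a chain map $X\to\Gamma_\fp I^\bullet$. Only finitely many components of this chain map are nonzero. Its image therefore lies in $(0:_{I^\bullet}\fp^m)$ for some $m$, and this complex represents $D_m^{\oplus r}$. By adjunction we obtain
\[
\theta':D_n\to F^e_*D_m^{\oplus r}\qquad\text{with}\qquad (F^e_*\iota_m^{\oplus r})\circ\theta'=\theta\circ\iota_n.
\]
Thus, for all $\fq\supseteq\fp$,
\begin{equation}\label{eq-theta2}
\ker\cH_\fq(\theta')=\{u\in E_\fq:\fp^nu=0,\ xu^q=0\}.
\end{equation}

\emph{Step 3. Passage to general $\fq$.} By Theorem~\ref{thm-lyu}(2), $D_n$ and $D_m$ lie in $D^b_{\mathrm{coh}}(R)$. Their localizations at $\fp$ are concentrated in degree $0$. After inverting an element outside $\fp$, they are finitely generated modules killed by a power of $\fp$, and $\theta'$ is a map of modules. Let $V$ be its kernel and $N$ its image. For general $\fq$, Lemma~\ref{lem-flat} and the exact sequence $\cH_\fq(V)\to\cH_\fq(D_n)\to\cH_\fq(N)$ show that the module \eqref{eq-theta2} is a quotient of $\cH_\fq(V)$.

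For $\fq=\fp$ the module \eqref{eq-theta2} is $V_\fp$. It is killed by $\fo(L)$, by Lemma~\ref{lem-order} and the choice of $L$. As $V$ is finitely generated, we may invert one more element outside $\fp$ and assume that $\fo(L)V=0$. Then $\fo(L)$ kills $\cH_\fq(V)$, and hence the module \eqref{eq-theta2}, for general $\fq$.
\end{proof}

\subsection{The global case}
\begin{proof}[Proof of Theorem~\ref{thm-order}]
Let $R\to R'$ be faithfully flat and \'etale. If the theorem holds for $R'$, then some ideal of $R'$ satisfies \eqref{eq-J}. By Lemma~\ref{lem-order} it is the smallest of the $\fo(L)R'$, so the theorem holds for $R$. By Theorem~\ref{thm-lyu} we may therefore assume that $R$ has a pseudo-dualizing complex.

Let $\fp$ be a prime. Choose $L$ with $\fo(L)R_\fp$ smallest, using Proposition~\ref{prop-local}, and put $\fo=\fo(L)$. We claim that $\fo R_\fq$ is smallest for general $\fq\supseteq\fp$. By the Artin--Rees lemma there is $n\geqslant 1$ with
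\[
\fp^n\cap\fo\subseteq\fp\fo.
\]
Let $\fq\supseteq\fp$ satisfy the conclusion of Proposition~\ref{prop-generic} for this $n$. Take any $L'\supseteq L$ and put $\fo'=\fo(L')\subseteq\fo$. An element $u\in E_\fq$ killed by $\fo'+\fp^n$ satisfies $xu^q=0$ by Lemma~\ref{lem-order}(1), so it is killed by $\fo$. The annihilator in $R_\fq$ of $(0:_{E_\fq}\fc)$ is $\fc R_\fq$ for every ideal $\fc$. Hence $\fo R_\fq\subseteq(\fo'+\fp^n)R_\fq$. Since $\fo'\subseteq\fo$, this gives
\[
\fo R_\fq=\fo'R_\fq+(\fp^n\cap\fo)R_\fq\subseteq\fo'R_\fq+\fp\fo R_\fq.
\]
Nakayama's lemma yields $\fo R_\fq=\fo'R_\fq$, which proves the claim.

By noetherian induction, $\Spec R$ is a finite union of subsets $Z_i$, each with a module $L_i$ such that $\fo(L_i)R_\fq$ is smallest for all $\fq\in Z_i$. The ideal $\fo(\sum_iL_i)$ is then smallest at every prime, so it is contained in every $\fo(L)$.
\end{proof}

\section{Test Elements in Characteristic \texorpdfstring{$p$}{p}}\label{sn-p}
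Let $R$ be quasi-excellent of characteristic $p$. We use two consequences of Theorem~\ref{thm-order} and Lemma~\ref{lem-order}. First, for a regular map $R\to R'$, the ideal $\fo_e(x)R'$ satisfies \eqref{eq-J}, so it is the ideal $\fo_e(x)$ of the ring $R'$. Second, every module embeds in an injective module, so
\begin{equation}\label{eq-all}
xu^q=0\ \Longrightarrow\ \fo_e(x)u=0
\end{equation}
for every element $u$ of every $R$-module. These facts take the place of the maps $F^e_*R\to R$ in the argument of \cite{HH89}; compare also \cite{Sha10}.

\begin{prop}\label{prop-cube}
Suppose that $c\in\fo_1(1)$ and that $R_c$ is regular. Then $c^3\in\tau_b(R')$ for every regular map $R\to R'$.
\end{prop}
\begin{proof}
First let $R'=R$. We claim that, in any module,
\begin{equation}\label{eq-frob}
u^q=0\ \Longrightarrow\ c^2u=0.
\end{equation}
This is clear for $q=1$. If $u^{pq}=0$, then $c^2u^p=0$ by induction, so $(cu)^p=0$. Now $c^2u=0$ by \eqref{eq-all}.

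Let $u\in0^*_M$, say $du^q=0$ for all $q\geqslant q_0$, where $d\in R^\circ$. Let $\fq$ be a prime not containing $c$, and let $v$ generate the socle of $E_R(R/\fq)$ over the regular ring $R_\fq$. The annihilator of $v^q$ in $R_\fq$ is $\fq^{[q]}R_\fq$, so $dv^q\neq0$ for large $q$. Thus $\fo_e(d)\not\subseteq\fq$ for large $e$. It follows that $c^k\in\sum_e\fo_e(d)$ for some $k$.

Fix a power $q'\geqslant\max(q_0,k)$ of $p$. We have $d(u^{q'})^q=0$ for every $q$, so \eqref{eq-all} gives $c^ku^{q'}=0$. Hence $(cu)^{q'}=0$, and $c^3u=0$ by \eqref{eq-frob}.

Now let $R'$ be arbitrary, let $M$ be an $R'$-module, and let $u\in0^*_M$. For a maximal ideal $\fn$ of $R'$, the ring $A=\widehat{R'_\fn}$ is excellent, and $R\to A$ is regular by Theorem~\ref{thm-reg}(2). So $c$ satisfies the hypotheses in $A$. By flatness $1\otimes u\in0^*_{A\otimes M}$, and the first part shows that $1\otimes c^3u=0$. Thus $c^3u$ vanishes in $M_\fn$ for every $\fn$.
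\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-A} in characteristic $p$]
Let $c\in\fa$. The Frobenius map of the regular ring $R_c$ is faithfully flat, so $\fo_1(1)R_c=R_c$ by \eqref{eq-J}. Hence Proposition~\ref{prop-cube} applies to a power of $c$. Apply this to each of finitely many generators of $\fa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-B}]
Since $R$ is reduced, Theorem~\ref{thm-A} gives $t\in R^\circ$ that lies in $\tau_b(R')$ for every regular map $R\to R'$. By flatness $t\in(R')^\circ$. For an $R'$-module $M$, the condition $u\in0^*_M$ implies $u^q\in0^*_{F^e(M)}$ for all $q$. So $u\in0^*_M$ if and only if $tu^q=0$ for all $q$. Put
\[
J=\sum_{e\geqslant0}\fo_e(t)\subseteq R.
\]
By \eqref{eq-J}, $0^*_E=(0:_EJ)$ for every injective $R'$-module $E$. Embedding an arbitrary module in an injective one gives $JR'\subseteq\tau_b(R')$. Taking the class of $1$ in the injective hull of $R'/JR'$ gives the reverse containment. So $\tau_b(R')=JR'$ for every $R'$, including $R'=R$.
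\end{proof}

\section{Test Elements in Characteristic 0}\label{sn-0}
Let $K$ be a field of characteristic $0$. We show that $u\in0^{*K}_M$ forces $u\otimes w=0$ in $M\otimes W_Y$ for every $w\in W_Y$.

\subsection{The affine case}
We need the following theorem of Hara, Mehta--Srinivas and Smith \cite{MS97,Smi00,Har01}, which is stated in Matlis dual form in \cite[Section 5]{Har01}.

\begin{thm}\label{thm-hara}
Let $C$ be a normal finitely generated $K$-domain, let $Y\to\Spec C$ be projective and birational with $Y$ smooth, and let $W=\Gamma(Y,\omega_{Y/K})$. Spread these data out over a finitely generated $\ZZ$-subalgebra $\cA\subseteq K$. For the residue field $\kappa$ of every closed point in a dense open subset of $\Spec\cA$, the module $W_\kappa$ is the parameter test module of $C_\kappa$. That is, it is the smallest submodule of $\omega_{C_\kappa}$ that is nonzero at every minimal prime and stable under the trace of Frobenius $\Phi:F_*\omega_{C_\kappa}\to\omega_{C_\kappa}$.
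\end{thm}

The next lemma is the comparison between tight closure and canonical alteration closure for affine algebras from \cite{EMRS}. We include a proof of the form that we need.

\begin{lem}\label{lem-affine}
Let $C$ be a finitely generated $K$-domain, let $Y$ be a connected regular alteration of $\Spec C$, and let $W=\Gamma(Y,\omega_{Y/K})$. If $u\in0^{*K}_M$, then $u\otimes w=0$ in $M\otimes_CW$ for all $w\in W$.
\end{lem}
\begin{proof}
By persistence we may replace $C$ by $\Gamma(Y,\cO_Y)$, and so assume that $C$ is normal and $Y$ is birational over it. Spread out all the data over $\cA$. For a general closed point with residue field $\kappa$, there are $d\in C_\kappa^\circ$ and $e_0$ with $du_\kappa^{p^e}=0$ for $e\geqslant e_0$. The submodule
\[
\sum_{e\geqslant e_0}\Phi^e\bigl(F^e_*(dW_\kappa)\bigr)\subseteq W_\kappa
\]
is $\Phi$-stable and nonzero at every minimal prime. By Theorem~\ref{thm-hara} it equals $W_\kappa$.

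For $v\in W_\kappa$ and $e\geqslant e_0$, apply the linear map $F^e_*C_\kappa\to W_\kappa$, $F^e_*a\mapsto\Phi^e(F^e_*(av))$, to the relation $u_\kappa\otimes F^e_*d=0$. This gives $u_\kappa\otimes\Phi^e(F^e_*(dv))=0$. Hence $u_\kappa\otimes w_\kappa=0$. By generic freeness we may assume that the cyclic submodule of $M_\cA\otimes W_\cA$ generated by $u_\cA\otimes w_\cA$, and the quotient by it, are free over $\cA$. This submodule has a zero fiber, so it is zero.
\end{proof}

\subsection{The complete local case}
\begin{prop}\label{prop-complete}
Let $A$ be a complete local domain containing $K$, and let $Y$ be a connected regular alteration of $\Spec A$. If $u\in M$ is in the direct $K$-tight closure of $0$, then $u\otimes w=0$ in $M\otimes_AW_Y$ for all $w\in W_Y$.
\end{prop}
\begin{proof}
Let $(M,u)$ be the base change of $(M_0,u_0)$ along $C_0\to A$, where $C_0$ is a finitely generated $K$-algebra and $u_0\in0^{*K}_{M_0}$. In characteristic $0$ the field $K$ lies in a coefficient field, so $A=T/I$ for a complete regular local $K$-algebra $T$. Embed $Y$ in $\PP^n_A\subseteq\PP^n_T$, and let $r$ be its codimension in $\PP^n_T$. If $\mathcal N$ is the normal bundle of $Y$ in $\PP^n_T$, then
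\begin{equation}\label{eq-omega}
\omega_Y\cong\det\mathcal N\otimes\omega_{\PP^n_T/T}|_Y.
\end{equation}

By Theorem~\ref{thm-reg}(3), $T$ is a filtered colimit of smooth $K$-algebras. By the limit results of \cite[\S8]{EGA}, there are a smooth $K$-algebra $T_0\to T$, an ideal $I_0\subseteq T_0$ with $I_0T=I$, and a closed subscheme $Y_0\subseteq\PP^n_{T_0/I_0}$ such that:
\begin{enumerate}
\item $Y_0\times_{T_0}T=Y$;
\item near each point of $Y_0$, its ideal in $\PP^n_{T_0}$ is generated by $r$ elements;
\item the map $C_0\to A$ factors through a $K$-algebra map $C_0\to T_0/I_0$.
\end{enumerate}

Let $\fm_0\subseteq T_0$ be the contraction of the maximal ideal of $T$. By (1), each point $y_0\in Y_0$ over $\fm_0$ is the image of a point $y\in Y$. The $r$ equations of $Y_0$ at $y_0$ generate the ideal of $Y$ at $y$, so they are part of a regular system of parameters of $\PP^n_T$ at $y$. They are then part of a regular system of parameters of $\PP^n_{T_0}$ at $y_0$, because a linear dependence in $\fm_{y_0}/\fm_{y_0}^2$ would give one in $\fm_y/\fm_y^2$. Thus $Y_0$ is regular of codimension $r$ along its fiber over $\fm_0$.

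This condition is open and $Y_0$ is proper over $T_0$. After inverting an element of $T_0\setminus\fm_0$, which is a unit in $T$, we may assume that $Y_0$ is smooth of codimension $r$ and that $\omega_{T_0/K}$ is trivial. We replace $Y_0$ by the connected component that contains the image of $Y$.

Let $C$ be the coordinate ring of the reduced image of $Y_0$ in $\Spec T_0/I_0$. An element of $T_0$ that vanishes on $Y_0$ vanishes on $Y$, and hence in $A$. So we have maps $C_0\to C\to A$. By (1), the fiber of $Y_0$ over the image of the generic point of $\Spec A$ is nonempty and finite. Hence $Y_0\to\Spec C$ is generically finite, and so it is a regular alteration. Put $W_0=\Gamma(Y_0,\omega_{Y_0/K})$. By persistence and Lemma~\ref{lem-affine},
\[
u_0\otimes w_0=0\quad\text{in }M_0\otimes_{C_0}W_0\quad\text{for all }w_0\in W_0.
\]

It remains to show that $W_0$ generates $W_Y$ over $A$. The local equations of $Y_0$ form a regular sequence both on $\PP^n_{T_0}$ and on $\PP^n_T$. It follows that the normal bundle of $Y_0$ pulls back to $\mathcal N$, so $\omega_{Y_0/K}$ pulls back to $\omega_Y$ by \eqref{eq-omega}. Comparing Koszul complexes also shows that $Y_0$ and $T$ are Tor-independent over $T_0$. Therefore
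\[
\RG(Y_0,\omega_{Y_0/K})\otimes^{\mathrm L}_{T_0}T\cong\RG(Y,\omega_Y).
\]
By Grauert--Riemenschneider vanishing \cite{GR70}, $\RG(Y_0,\omega_{Y_0/K})=W_0$. Taking $H^0$ gives $W_0\otimes_{T_0}T\cong W_Y$.
\end{proof}

\subsection{The quasi-excellent case}
\begin{proof}[Proof of Theorem~\ref{thm-C}]
Let $M$ be a finitely generated $R'$-module, let $u\in0^{*K}_M$, and let $w\in W_Y$. We claim that $u\otimes w=0$ in $M\otimes_RW_Y$. This can be checked after tensoring with $A=\widehat{R'_\fn}$ for each maximal ideal $\fn$ of $R'$.

The map $R\to A$ is regular by Theorem~\ref{thm-reg}(2). By \eqref{eq-W}, $W_Y\otimes_RA=\bigoplus_iW_{Y_i}$, where the $Y_i$ are the connected components of $Y_A$. Each $Y_i$ is a regular alteration of $\Spec A/P_i$ for a minimal prime $P_i$ of $A$. By definition, the image of $u$ in $M\otimes_{R'}A/P_i$ is in the direct $K$-tight closure of $0$. So Proposition~\ref{prop-complete} proves the claim.

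Applying any $\varphi\in\Hom_R(W_Y,R)$ gives $\varphi(w)u=0$. Hence $\tr(W_Y)R'\subseteq\tau_K(R')$. The last assertion follows from McDonald's theorem, recalled in Section~\ref{ssn-alt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-A} in characteristic $0$]
First suppose that $R$ is reduced. Let $R\to R_1$ be a faithfully flat \'etale map such that $R_1$ has a pseudo-dualizing complex, and let $Y$ be a resolution of $\Spec R_1$. The module $W_Y$ is invertible on the regular locus, so $\fa^NR_1\subseteq\tr(W_Y)$ for some $N$.

Let $R\to R'$ be regular, and let $u\in0^{*K}_M$ for a finitely generated $R'$-module $M$. The ring $R_1'=R_1\otimes_RR'$ is faithfully flat and \'etale over $R'$, and the map $R_1\to R_1'$ is regular. By persistence and Theorem~\ref{thm-C}, $\fa^Nu$ vanishes in $M\otimes_{R'}R_1'$, and hence in $M$.

In general, let $\fb$ be the nilradical of $R$. It is supported in $V(\fa)$, so $\fa^k\fb=0$ for some $k$. The reduced case, applied to $R/\fb\to R'/\fb R'$, gives $\fa^Nu\subseteq\fb M$ with $N$ depending only on $R$ and $\fa$. Thus $\fa^{N+k}u=0$.
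\end{proof}

\section{Jacobian Ideals}\label{sn-jac}
We now prove Theorem~\ref{thm-D}. After adjoining power series variables, we realize the determinant as a relative Jacobian over a Noether normalization. We then use the classical formula of Tate and Scheja--Storch \cite{SS75} relating the Jacobian to the trace, which we reprove in the form needed.

\begin{proof}[Proof of Theorem~\ref{thm-D}]
Put $\Delta=\det(\delta_i(f_j))$. In characteristic $p$ it suffices to show that $\Delta\in\tau_b(R)$, by Theorem~\ref{thm-B}. In characteristic $0$, the complex $\RHom_T(R,T)$ is pseudo-dualizing, and by Theorem~\ref{thm-C} it suffices to show that $\Delta\in\tr(W_Y)$ for a resolution $Y$.

Both ideals commute with completion at maximal ideals, by Theorem~\ref{thm-B} and \eqref{eq-W}. The derivations extend to these completions, and the hypotheses on $I$ are preserved. So we may assume that $T=k[[x_1,\dots,x_n]]$. We may also assume that $h\geqslant1$, since otherwise $R$ is regular.

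If a minimal prime $P$ of $I$ has height less than $h$, then $I_P$ is generated by fewer than $h$ elements. The matrix $(\delta_i(f_j))$ then has rank less than $h$ modulo $P$, so $\Delta\in P$. We may therefore assume that some minimal primes of $I$ have height $h$. Let $I_1$ be their intersection.

\emph{Step 1. A Noether normalization.} Let $S=T[[t_1,\dots,t_h]]$, so that $\dim S/I_1S=n$. We choose successively
\[
x_j'\in x_j-\sum_i\delta_i(x_j)t_i+(t)^2S,\qquad j=1,\dots,n,
\]
outside those minimal primes of $I_1S+(x_1',\dots,x_{j-1}')$ that do not contain $(t)$. This is possible by prime avoidance for cosets \cite[Theorem 124]{Kap74}. By induction, each prime over $I_1S+(x'_1,\dots,x'_j)$ that does not contain $(t)$ has dimension at most $n-j$. Hence every prime over $I_1S+(x'_1,\dots,x'_n)$ contains $(t)$, and so is the maximal ideal.

The rule $a\mapsto a-\sum_i\delta_i(a)t_i$ defines a local homomorphism $T\to S/(t)^2$. Its restriction to $k$ lifts to $S$, because $k$ is formally smooth over the prime field. Sending $x_j$ to $x_j'$, we obtain a lift $\sigma:T\to S$ of the whole homomorphism. Put $T'=\sigma(T)$. Then $S=T'[[t_1,\dots,t_h]]$, and $S/I_1S$ is finite over the regular ring $T'$.

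Let $\partial_i$ be the $T'$-derivation $\partial/\partial t_i$ of $S$. From $\partial_i(\sigma(a))=0$ we get $\partial_i(a)\equiv\delta_i(a)$ modulo $(t)$ for $a\in T$. Thus
\[
\widetilde\Delta:=\det(\partial_i(f_j))\equiv\Delta\pmod{(t)}.
\]
Let $\widetilde R=S/IS=R[[t]]$. If $\widetilde\Delta=0$ in $\widetilde R$, we are done. Otherwise let $Q$ be the quotient of $\widetilde R$ by the intersection of the minimal primes that do not contain $\widetilde\Delta$. By the rank argument above, these primes have height $h$ in $S$. So $Q$ is reduced, and finite and torsion-free over $T'$. It is generically \'etale over $T'$ because $\widetilde\Delta$ kills $\Omega_{Q/T'}$. Let $\omega_Q=\Hom_{T'}(Q,T')$, and let $\Tr\in\omega_Q$ be the trace.

\emph{Step 2. There is an $S$-linear map $\beta:\omega_Q\to\widetilde R$ with $\beta(\Tr)=\widetilde\Delta$.} The kernel of the multiplication map $\mu:S\otimes_{T'}Q=Q[[t]]\to Q$ is generated by the elements $z_j=t_j\otimes1-1\otimes t_j$. Write $f_i\otimes1=\sum_ja_{ij}z_j$ and put $B=\det(a_{ij})$. Differentiation gives $\mu(a_{ij})=\partial_j(f_i)$, so $\mu(B)=\widetilde\Delta$. By Cramer's rule, $\ker\mu$ kills the image of $B$ in $\widetilde R\otimes_{T'}Q$. Hence $(s\otimes1)B=(1\otimes s)B$ in that ring for all $s\in S$, and
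\[
\beta(\lambda)=(1\otimes\lambda)(B)\in\widetilde R
\]
defines an $S$-linear map.

We check that $\beta(\Tr)=\widetilde\Delta$ at each minimal prime of the reduced ring $\widetilde R$. At a minimal prime outside $\Spec Q$ both sides vanish. For the others, let $\mathcal L=Q\otimes_{T'}\Frac T'$, an \'etale algebra over $\Frac T'$. The image of $B$ in $\mathcal L\otimes\mathcal L$ is $(\widetilde\Delta\otimes1)\varepsilon$, where $\varepsilon$ is the diagonal idempotent. Since $(1\otimes\Tr)(\varepsilon)=1$, the equality follows.

\emph{Step 3. Characteristic $p$.} We adapt the trace argument of \cite[Section 6]{HH90}. Let $M$ be an $R$-module and $u\in0^*_M$, say $du^q=0$ for $q\gg0$ with $d\in R^\circ$. The image of $d$ in $Q$ is a nonzerodivisor, so it has a nonzero multiple $d'\in T'$. Then $(d')^{1/q}\otimes u=0$ in $Q^{1/q}\otimes_RM$ for $q\gg0$. Since $T'$ is a complete regular local ring, for $q\gg0$ there is a $T'$-linear map $\varphi:(T')^{1/q}\to T'$ with $\varphi((d')^{1/q})=1$.

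As $Q$ is generically \'etale, $\Tr(a^q)=\Tr(a)^q$ for $a\in Q$. So the map $\Tr^{1/q}:Q^{1/q}\to(T')^{1/q}$ extends $\Tr$, and the $Q$-linear map
\[
Q^{1/q}\to\omega_Q,\qquad z\mapsto\bigl(a\mapsto\varphi(\Tr^{1/q}(az))\bigr),
\]
sends $(d')^{1/q}$ to $\Tr$. Compose it with $\beta$ and with $\widetilde R\to\widetilde R/(t)=R$. We obtain an $R$-linear map $Q^{1/q}\to R$ that sends $(d')^{1/q}$ to $\Delta$. Therefore $\Delta u=0$, and so $\Delta\in\tau_b(R)$.

\emph{Step 4. Characteristic $0$.} The map $R\to\widetilde R$ is regular. Let $Z$ be the union of the components of $Y\times_R\widetilde R$ that dominate components of $\Spec Q$. Then $W_Z$ is a direct summand of $W_Y\otimes_R\widetilde R$.

The morphism $Z\to\Spec T'$ is a generically \'etale projective morphism of regular schemes. It is thus a local complete intersection of relative dimension $0$, and $\omega_Z\cong\omega_{Z/T'}$. The Jacobian determinant of this morphism is a global section of $\omega_{Z/T'}$. The duality map $\Gamma(Z,\omega_{Z/T'})\to\omega_Q$ sends it to $\Tr$: this holds on the finite \'etale generic fiber, and $\omega_Q$ is torsion-free. Composing with $\beta$ and using \eqref{eq-W}, we obtain
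\[
\widetilde\Delta\in\tr(W_Y\otimes_R\widetilde R)=\tr(W_Y)\widetilde R.
\]
Reduction modulo $(t)$ gives $\Delta\in\tr(W_Y)$.
\end{proof}

\end{document}
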